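\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\lVert #1\rVert}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\G}{\Gamma}
\newcommand{\g}{\gamma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Rt}{\widetilde R}

\title[Angles in variable negative curvature]{Angles in variable negative curvature:\\ Pair correlation and gaps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The initial directions of the geodesic arcs between two points of a closed negatively curved surface equidistribute. Their fine-scale statistics have so far been known only in constant curvature. We determine the pair correlation and the gap distribution for every smooth negatively curved metric. If the curvature is not constant, the pair correlation of the first $N$ directions diverges at the mean spacing. It converges instead at the scale $N^{-1/D}$, to a multiple of $s^D$, where $D<1$ solves a pressure equation, and the gaps are asymptotically log-normal. After unfolding by the Patterson--Sullivan measure, both statistics converge for every metric, with explicit limits. It follows that either statistic detects constant curvature.
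\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma=\G\backslash X$ be a closed oriented surface with a smooth metric of negative curvature, $X$ its universal cover, and $x,y\in X$. Put
\[
\G_T:=\{\g\in\G: 0<d(x,\g y)\le T\},\qquad N=N(T):=\#\G_T .
\]
The elements of $\G_T$ correspond to the geodesic arcs of length at most $T$ between two points of $\Sigma$. Margulis \cite{Ma} showed that $N$ is asymptotic to a multiple of $e^{hT}$, where $h$ is the topological entropy of the geodesic flow. The directions in which the points $\g y$ are seen from $x$ equidistribute with respect to the Patterson--Sullivan measure \cite{Ma,Ro}.

In constant curvature much finer information is available. The pair correlation of these directions was computed for the modular group by Boca, Pa\c{s}ol, Popa and Zaharescu \cite{BPPZ,BPZ}, for all Fuchsian lattices by Kelmer and Kontorovich \cite{KK}, and in higher dimensions by Risager and S\"odergren \cite{RS}. Marklof and Vinogradov \cite{MV} obtained all local statistics, including the gap distribution. Zhang \cite{Zh} and Lutsko \cite{Lu} treated groups of infinite covolume. These works all rely on the homogeneity of hyperbolic space. In variable curvature, correlations between \emph{lengths} have been studied \cite{PS}, but we know of no earlier result on the fine-scale statistics of directions.

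Here we find the pair correlation and the gap distribution for an arbitrary $\Sigma$. Write $\angle(\g,\g')$ for the angle at $x$ between $\g y$ and $\g'y$, and consider
\[
R_T(r):=\frac1N\,\#\{(\g,\g')\in\G_T^2:\ \g\ne\g',\ \angle(\g,\g')\le r\}.
\]
In constant curvature $R_T(s/N)$ has a finite limit for each $s>0$. To describe what happens in general, let $U(v)>0$ be the geodesic curvature, at the foot of the unit vector $v$, of the horocycle centred at the forward endpoint of $v$. Let $P$ denote topological pressure for the geodesic flow, and define $D$ by
\begin{equation}\label{defD}
P(DU)=2h .
\end{equation}
In constant curvature $U\equiv h$ and $D=1$.

\begin{theorem}\label{thm-pair}
Assume that the curvature of $\Sigma$ is not constant. Then $0<D<1$, and there is a constant $c(x)>0$, independent of $y$, such that
\[
R_T(r)=\big(c(x)+o(1)\big)Nr^D+o(1)\qquad(T\to\infty)
\]
for every positive function $r=r(T)$ tending to $0$. In particular, for every $s>0$,
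\[
\lim_{T\to\infty}R_T\big(sN^{-1/D}\big)=c(x)s^D
\qquad\text{and}\qquad
R_T(s/N)\sim c(x)s^DN^{1-D}.
\]
\end{theorem}

\begin{remark}
The constant $c(x)$ is given in \eqref{cx}. The hypothesis on the curvature cannot be dropped, since the limit found in \cite{KK} is not linear in $s$.
\end{remark}

The $N$ directions, counted with multiplicity, cut the unit tangent circle at $x$ into $N$ arcs. We call their lengths the \emph{gaps}. Let $\chi$ be the mean of $U$ for the measure of maximal entropy.

\begin{theorem}\label{thm-gaps}
Assume that the curvature of $\Sigma$ is not constant. There is a constant $\sigma>0$, depending only on $\Sigma$, such that for every $z\in\R$ the proportion of gaps not exceeding $\exp(-\chi T+z\sigma\sqrt T)$ tends to
\[
\frac1{\sqrt{2\pi}}\int_{-\infty}^z e^{-t^2/2}\,dt .
\]
\end{theorem}

\begin{remark}
Thus three scales that coincide in constant curvature separate. The mean gap has order $e^{-hT}$, a typical gap has size $e^{-(\chi+o(1))T}$, and the pair correlation converges at the scale $e^{-hT/D}$. By Lemma \ref{exponents} we have $h<\chi<h/D$.
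\end{remark}

The behaviour known from constant curvature reappears if the directions are first unfolded. Let $\bar\mu_x$ be the Patterson--Sullivan probability measure at $x$, and call $N\bar\mu_x(J)$ the \emph{unfolded length} of an arc $J$ of directions. Let $\Rt_T(s)$ be $N^{-1}$ times the number of ordered pairs of distinct elements of $\G_T$ whose directions are joined by an arc of unfolded length at most $s$.

\begin{theorem}\label{thm-unfolded}
Let $\Sigma$ be arbitrary, and let $w_M,\ell_M$ ($M\in\G$) be the functions on $\partial X$ defined in \eqref{defwl}.
\begin{enumerate}[(i)]
\item For every $s>0$ the quantity $\Rt_T(s)$ converges to the finite limit
\begin{equation}\label{Rformula}
\Rt(s)=\sum_{M\in\G\setminus\{1\}}\int_{\partial X}\Big(w_M-\frac{\abs{\ell_M}}s\Big)_+\,d\bar\mu_y .
\end{equation}
\item We have $\Rt(s)\to0$ as $s\to0$. The function $\Rt$ is locally Lipschitz on $(0,\infty)$, and its right derivative
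\[
\Rt'(s)=\frac1{s^2}\sum_{M\ne1}\int_{\{\abs{\ell_M}\le sw_M\}}\abs{\ell_M}\,d\bar\mu_y
\]
tends to $2$ as $s\to\infty$.
\item The distribution of the unfolded gaps converges to a probability measure on $(0,\infty)$, given by \eqref{gapformula}.
\end{enumerate}
None of these limits depends on $x$.
\end{theorem}

\begin{remark}
Our results concern closed surfaces, and we give no rates of convergence. In higher dimensions the geodesic flow does not expand horospheres conformally, and our proofs of Theorems \ref{thm-pair} and \ref{thm-gaps} do not apply.
\end{remark}

We outline the method. For Theorem \ref{thm-unfolded} we sort pairs by their relative position $M=\g^{-1}\g'$, as in \cite{BPPZ,KK,RS}, and apply Roblin's equidistribution theorem for each $M$. Large $M$ are discarded by counting pairs according to the point nearer to $x$, as in \cite[Section 6]{RS}.

In Theorem \ref{thm-pair}, by contrast, any finite set of $M$ contributes $o(1)$. The main term comes from rare directions in which exponentially many orbit points lie close together. It is governed by the correlation integral of $\bar\mu_x$. That the exponent of such an integral solves a pressure equation belongs to the multifractal theory of Gibbs measures \cite{PW}, and exact asymptotics for self-similar measures go back to \cite{LW}. We obtain exact asymptotics by writing the integral as an average over a large circle, with respect to a second Gibbs measure, and using the mixing of a time change of the geodesic flow. Strict convexity of the pressure then lets us pass from the integral to the count far below the mean spacing. Theorem \ref{thm-gaps} uses a central limit theorem to compare two Gibbs measures, an idea familiar from \cite{PUZ}.

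Section \ref{prereq} collects the results we quote. Section \ref{rescaling} studies how measures on the circle at infinity rescale along a geodesic. The correlation integrals are evaluated in Section \ref{masses} and compared with orbit counts in Section \ref{counts}. The theorems are proved in Section \ref{proofs}, and Section \ref{rigidity} derives the characterization of constant curvature.

\subsection*{Notation}
Implied constants may depend on $\Sigma$, $x$, $y$ and the potential under discussion. Other dependencies are shown by subscripts. For a finite measure $\omega$ we write $\norm\omega$ for its mass and $\bar\omega=\omega/\norm\omega$.

\section{Prerequisites}\label{prereq}

\subsection{Shadows}
Let $SX$ be the unit tangent bundle, $\pi:SX\to X$ the projection, and $g_t$ the geodesic flow. We orient the circle at infinity $\partial X$ and put $\overline X=X\cup\partial X$. The endpoints of the geodesic through $v\in SX$ are $v^\pm$, and $v(p,\xi)$ is the unit vector at $p$ pointing to $\xi$. The Gromov product based at $q$ is written $(\cdot|\cdot)_q$. For $\g\in\G_T$ we put $t_\g=d(x,\g y)$. We let $v_\g$ be the unit vector at $\g y$ pointing away from $x$, and we call $\xi_\g=v_\g^+$ the direction of $\g$.

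The \emph{shadow} $I(v)$ is the closed arc of those $\xi\in\partial X$ for which $v(\pi v,\xi)$ makes an angle at most $\pi/2$ with $v$. The point $v^+$ divides it into two halves $I^\pm(v)$. Distinct perpendiculars to a geodesic do not meet, so $I(g_tv)$ decreases with $t$. Since the curvature is bounded above by a negative constant, triangle comparison gives a constant $C_0$ with the following property.

\begin{lemma}\label{thin}
Let $\xi\in I(v)$, and let $p=\pi g_{-t}v$ with $t\ge0$, or $p=v^-$. Then the geodesic from $p$ to $\xi$ passes within distance $C_0$ of $\pi v$.
\end{lemma}

\subsection{Gibbs densities}
A \emph{potential} is a H\"older function $F$ on $S\Sigma$, which we also view on $SX$. Its pressure $P(F)$ is the supremum of $h_m+\int F\,dm$ over all invariant probability measures $m$, where $h_m$ is the entropy. In particular $P(0)=h$. We put $F^\circ=F-P(F)$, and $\int_p^q$ denotes integration along the geodesic from $p$ to $q$. We use the following standard facts; see \cite{BR} and \cite[Chapters 3, 5, 6]{PPS}.

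\begin{theorem}\label{gibbs}
Let $F$ be a potential.
\begin{enumerate}[(i)]
\item The supremum defining $P(F)$ is attained by a unique measure $m_F$, which is ergodic. We have $m_F=m_{F'}$ if and only if $F-F'$ is cohomologous to a constant.
\item There is a $\G$-equivariant family $(\omega_p)_{p\in X}$ of finite, non-atomic, fully supported measures on $\partial X$, unique up to a scalar, such that
\begin{equation}\label{conformal}
\frac{d\omega_p}{d\omega_q}(\xi)=\exp\lim_{z\to\xi}\Big(\int_p^zF^\circ-\int_q^zF^\circ\Big).
\end{equation}
The right-hand side is continuous in $(p,q,\xi)$.
\item The function $\exp(-\int_p^qF^\circ)\,\frac{d\omega_p}{d\omega_q}(\xi)$ extends to a continuous positive function on $\{(p,q,\xi)\in\overline X\times X\times\partial X:p\ne\xi\}$.
\item In the coordinates $(v^-,v^+,\mathrm{time})$, the lift of $m_F$ to $SX$ is equivalent to $\check\omega\otimes\omega_x\otimes dt$, where $\check\omega$ is a finite, fully supported measure on $\partial X$.
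\end{enumerate}
\end{theorem}

We call $(\omega_p)$ the \emph{density} of $F$. The density of $F=0$ is the Patterson--Sullivan family $(\mu_p)$. For it, the function in (iii) equals $e^{2h(p|\xi)_q}$.

\subsection{The angle measure}
The function $U$ is a positive potential, and the weak stable foliation is $C^1$ \cite{HP}. Moreover $P(-U)=0$, and $m_{-U}$ is the Liouville measure. This is the theorem of Bowen and Ruelle \cite{BR} for the reversed flow. Let $\theta_p$ be the measure on $\partial X$ that assigns to an arc the angle it subtends at $p$. The next lemma is well known, and we include the short proof.

\begin{lemma}
The family $(\theta_p)$ is the density of $-U$.
\end{lemma}

\begin{proof}
As the weak stable foliation is $C^1$, the derivative $k(p,q,\xi)=(d\theta_p/d\theta_q)(\xi)$ exists and is continuous and $\G$-invariant. In the coordinates $(p,\xi)\in X\times\partial X$ the Liouville measure is $k(p,x,\xi)\,d\mathrm{area}(p)\,d\theta_x(\xi)$. The flow fixes $\xi$ and moves $p$ along a vector field of divergence $-U$. Invariance therefore gives $k(p,p',\xi)=\exp(-\int_p^{p'}U)$ for $p'$ on the ray from $p$ to $\xi$.

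For general $p,q$, let $p',q'$ tend to $\xi$ along the rays from $p,q$, with $d(p',q')\to0$. Then $k(p',q',\xi)\to1$ by cocompactness, and the chain rule yields \eqref{conformal}.
\end{proof}

\subsection{The exponents}
The function $t\mapsto P(tU)$ is continuous, strictly increasing and unbounded. For $q>0$ we may therefore define $D_q>0$ by
\[
P(D_qU)=(1+q)h,
\]
so that $D=D_1$. Katok \cite{Ka} proved that the Liouville measure of $\Sigma$ has maximal entropy only if the curvature is constant.

\begin{lemma}\label{exponents}
If the curvature is not constant, then $U$ is not cohomologous to a constant, and
\[
h<\chi<h/D,\qquad D_{1/2}>D/2 .
\]
In particular $D<1$.
\end{lemma}

\begin{proof}
Katok's theorem gives $m_{-U}\ne m_0$, which implies the first claim. Hence the measures $m_{tU}$, $t\in\R$, are distinct. Testing the variational principle with $m_0$ gives $0=P(-U)>h-\chi$ and $2h=P(DU)>h+D\chi$. Testing it with $m_{DU/2}$ gives
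\[
P(DU/2)<\tfrac12\big(P(0)+P(DU)\big)=\tfrac32h=P(D_{1/2}U).\qedhere
\]
\end{proof}

\subsection{Mixing and equidistribution}
Let $g^U_\lambda$ be the time change defined by $g^U_\lambda v=g_tv$ when $\int_0^tU(g_sv)\,ds=\lambda$. It preserves the probability measure $m_F^U$ proportional to $U\,dm_F$.

\begin{proposition}\label{mixing}
For every potential $F$, the flow $g^U_\lambda$ is mixing for $m_F^U$.
\end{proposition}

\begin{proof}
By symbolic dynamics, this system is a suspension of a Gibbs measure under a H\"older roof. It is mixing unless its periods lie in a discrete subgroup $c\Z$, $c>0$; see \cite{Ra2} and \cite[Chapter 6]{PP}. In that case the Liv\v{s}ic theorem gives a continuous map $S\Sigma\to\R/\Z$ that increases at speed $U/c$ along geodesics. Its cohomology class is positive on every closed orbit. But $H^1(S\Sigma;\R)=\pi^*H^1(\Sigma;\R)$, since the Euler characteristic is not zero. So the class takes opposite values on a closed geodesic and its reverse, a contradiction.
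\end{proof}

We also use Ratner's central limit theorem \cite{Ra1}. If $U$ is not cohomologous to a constant, then for some $\sigma>0$
\begin{equation}\label{clt}
T^{-1/2}\Big(\int_0^TU(g_sv)\,ds-\chi T\Big)\longrightarrow\mathcal N(0,\sigma^2)
\end{equation}
in distribution when $v$ has law $m_0$. By a theorem of Eagleson \cite{Ea}, the same holds for every law absolutely continuous with respect to $m_0$.

Finally, we need Roblin's theorem \cite[Th\'eor\`eme 4.1.1]{Ro}, which also fixes our normalization of $(\mu_p)$.

\begin{theorem}\label{roblin}
The family $(\mu_p)$ can be scaled so that, for all $p\in X$,
\[
e^{-hT}\sum_{d(p,\g y)\le T}\delta_{\g y}\otimes\delta_{\g^{-1}p}\longrightarrow\mu_p\otimes\mu_y
\]
weakly on $\overline X\times\overline X$. In particular $N\sim\norm{\mu_x}\norm{\mu_y}e^{hT}$.
\end{theorem}

\section{Rescaling}\label{rescaling}

Let $(\omega_p)$ be the density of $F$. For $v\in SX$ and $0\le t<\infty$, put $p=\pi g_{-t}v$ and
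\begin{equation}\label{rescaled}
\omega_{v,t}:=\exp\Big(-\int_p^{\pi v}F^\circ\Big)\,\omega_p .
\end{equation}
This is the measure of an observer at distance $t$ behind $v$, magnified to unit size on $I(v)$. By Theorem \ref{gibbs}(iii) the definition extends to $t=\infty$, giving a locally finite measure on $\partial X\setminus\{v^-\}$. The derivative $(d\omega_{v,t}/d\omega_x)(\xi)$ is positive and jointly continuous in $v$, $t\in[0,\infty]$ and $\xi\ne v^-$. Consequently, the $\omega_{v,t}$-mass of a closed arc avoiding $v^-$ depends continuously on $v$, $t$ and the endpoints of the arc.

\begin{lemma}\label{shadow}
Uniformly for $v\in SX$, $t\in[0,\infty]$ and real $s\ge-t$,
\[
\omega_{v,t}\big(I^\pm(g_sv)\big)\asymp\exp\int_0^sF^\circ(g_uv)\,du .
\]
Hence for every $L$ there is an $s_L\ge0$ with the following property. If $t\ge s_L$, then every arc with endpoint $v^+$ whose $\mu_{v,t}$-mass or $\theta_{v,t}$-mass is at most $L$ lies in $I(g_{-s_L}v)$.
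\end{lemma}

\begin{proof}
For $s=0$ the left-hand side is continuous and positive on the compact space $S\Sigma\times[0,\infty]$. The general case follows from the identity
\[
\omega_{v,t}=\exp\Big(\int_0^sF^\circ(g_uv)\,du\Big)\,\omega_{g_sv,t+s}.
\]
For the last claim, note that $F^\circ=-h$ for $\mu$ and $F^\circ=-U$ for $\theta$. In both cases the masses of $I^\pm(g_{-s}v)$ grow exponentially with $s$.
\end{proof}

Put
\[
S_t(\xi):=\int_0^tU\big(g_sv(x,\xi)\big)\,ds .
\]
This function converts Patterson--Sullivan mass into angle.

\begin{lemma}\label{convert}
Let $J$ be an arc containing $\xi$, with $\mu_x(J)=e^{-ht}$ and $t$ sufficiently large. Then $\log\theta_x(J)=-S_t(\xi)+O(1)$.
\end{lemma}

\begin{proof}
Let $v=v(x,\xi)$. For $s\ge0$, Lemma \ref{shadow} gives $\mu_x(I^\pm(g_sv))\asymp e^{-hs}$ and $\theta_x(I^\pm(g_sv))\asymp e^{-S_s(\xi)}$. Take a large constant $C$. Each half of $I(g_{t-C}v)$ has larger $\mu_x$-mass than $J$, so $J\subset I(g_{t-C}v)$. Each half of $I(g_{t+C}v)$ has $\mu_x$-mass less than $\mu_x(J)/2$, so $J$ contains one of them. Now compare $\theta_x$-masses.
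\end{proof}

Next we transfer the limit theorems of Section \ref{prereq} to circles centred at $x$, using Margulis's thickening argument.

\begin{lemma}\label{circles}
\begin{enumerate}[(i)]
\item If $(\omega_p)$ is the density of $F$ and $f\in C(S\Sigma)$, then
\[
\lim_{\lambda\to\infty}\int f\big(g^U_\lambda v(x,\xi)\big)\,d\bar\omega_x(\xi)=\int f\,dm_F^U .
\]
\item If the curvature is not constant and $\xi$ has law $\bar\mu_x$, then $(S_T(\xi)-\chi T)/\sqrt T$ converges in distribution to $\mathcal N(0,\sigma^2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $0<\epsilon\le1$, let $\xi$ have law $\bar\omega_x$, and put $v=v(x,\xi)$. The vectors with forward endpoint $\xi$ and foot at distance less than $\epsilon$ from $x$ form a set of finite positive $\check\omega\otimes dt$-measure. Choose $v'$ from this set according to the normalized measure. By Theorem \ref{gibbs}(iv), the law of $v'$ in $S\Sigma$ is absolutely continuous with respect to $m_F$.

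For some $\abs s\le\epsilon$, the vectors $g_sv'$ and $v$ lie on the same strong stable leaf at distance $O(\epsilon)$, so their forward orbits converge exponentially. If $\alpha\le1$ is a H\"older exponent of $U$, it follows that, uniformly in $t\ge0$,
\[
d(g_tv,g_tv')\ll\epsilon,\qquad \int_0^t\big(U(g_uv)-U(g_uv')\big)\,du\ll\epsilon^\alpha .
\]
Together with \eqref{clt}, the second bound proves (ii). Since $U$ is bounded below, the two bounds give $d(g^U_\lambda v,g^U_\lambda v')\ll\epsilon^\alpha$ for all $\lambda\ge0$. By Proposition \ref{mixing}, the expectation of $f(g^U_\lambda v')$ tends to $\int f\,dm^U_F$. Letting $\epsilon\to0$ proves (i).
\end{proof}

\section{Mass computations}\label{masses}

Let $B(\xi,r)$ be the arc of points of $\partial X$ that make an angle at most $r$ with $\xi$ at $x$. Let $(\nu^q_p)$ be the density of the potential $D_qU$.

\begin{theorem}\label{integral}
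For every $q>0$ there is a constant $c_q>0$, independent of $x$, such that
\[
\int\mu_x\big(B(\xi,r)\big)^q\,d\mu_x(\xi)\sim c_q\norm{\nu^q_x}\,r^{D_q}\qquad(r\to0).
\]
\end{theorem}

\begin{proof}
Write $\nu=\nu^q$. The relation $\xi\in B(\zeta,r)$ is symmetric, so by Fubini's theorem the integral equals
\begin{equation}\label{fubini}
\int\bigg(\int_{B(\zeta,r)}\frac{\mu_x(B(\xi,r))^q}{\nu_x(B(\xi,r))}\,d\mu_x(\xi)\bigg)\,d\nu_x(\zeta).
\end{equation}
Fix $\zeta$. Define $t$ by $S_t(\zeta)=\log(1/r)$, and put
\[
v=g_tv(x,\zeta)=g^U_{\log(1/r)}v(x,\zeta).
\]
Note that $t\to\infty$ as $r\to0$, uniformly in $\zeta$. By \eqref{rescaled} and the definition of $D_q$,
\[
\theta_x=r\,\theta_{v,t},\qquad \mu_x=e^{-ht}\mu_{v,t},\qquad \nu_x=r^{-D_q}e^{-(1+q)ht}\,\nu_{v,t}.
\]
The first identity says that $B(\xi,r)$ is the arc $B_{v,t}(\xi)$ that has $\theta_{v,t}$-mass $1$ on each side of $\xi$. When the other two are inserted, the powers of $e^{ht}$ cancel. The inner integral in \eqref{fubini} therefore equals $r^{D_q}\Psi(v,t)$, where
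\[
\Psi(v,t):=\int_{B_{v,t}(v^+)}\frac{\mu_{v,t}(B_{v,t}(\xi))^q}{\nu_{v,t}(B_{v,t}(\xi))}\,d\mu_{v,t}(\xi).
\]

By Lemma \ref{shadow}, this formula makes sense for every $v\in SX$ and $t\in[s_2,\infty]$, and all the arcs involved lie in $I(g_{-s_2}v)$, away from $v^-$. There the three measures are non-atomic, charge every open arc, and have densities that depend continuously on $(v,t)$. So the endpoints of $B_{v,t}(\xi)$ are continuous in $(v,t,\xi)$, and $\Psi$ is a positive continuous function on the compact space $S\Sigma\times[s_2,\infty]$. In particular $\Psi(\cdot,t)\to\Psi(\cdot,\infty)$ uniformly. Hence \eqref{fubini} equals
\[
r^{D_q}\Big(\int\Psi\big(g^U_{\log(1/r)}v(x,\zeta),\infty\big)\,d\nu_x(\zeta)+o(1)\Big).
\]
Lemma \ref{circles}(i) now gives the theorem, with $c_q=\int\Psi(\cdot,\infty)\,dm^U_{D_qU}$.
\end{proof}

For $q=1$ we obtain
\begin{equation}\label{cx}
\mathcal C(r):=\int\bar\mu_x\big(B(\xi,r)\big)\,d\bar\mu_x(\xi)\sim c(x)\,r^D,\qquad c(x):=\frac{c_1\norm{\nu^1_x}}{\norm{\mu_x}^2}.
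\end{equation}

\section{Approximating counts by masses}\label{counts}

For an arc $J$, with or without its endpoints, let $n_T(J)$ be the number of $\g\in\G_T$ with $\xi_\g\in J$. We call $T-t_\g$ the \emph{depth} of $\g$. We write $n_T^H(J)$ for the same count restricted to elements of depth at most $H$.

\subsection{Upper bounds}

\begin{lemma}\label{layer}
For every arc $J$ and every $k\ge0$, the number of $\g$ with $k<t_\g\le k+1$ and $\xi_\g\in J$ is $O(1+e^{hk}\mu_x(J))$.
\end{lemma}

\begin{proof}
The shadows $I(v_\g)$ of these elements are arcs that meet $J$ and have $\mu_x$-mass $\asymp e^{-hk}$. So their union has mass at most $\mu_x(J)+O(e^{-hk})$. If $\xi\in I(v_\g)$, then by Lemma \ref{thin} the point $\g y$ is at bounded distance from $\pi g_kv(x,\xi)$. The shadows therefore have bounded overlap, and the claim follows.
\end{proof}

\begin{lemma}\label{tail}
Let $H\ge1$. The number of pairs counted by $\Rt_T(s)$ in which some element has depth greater than $H$ is $O\big(Ne^{-hH}(H+s)\big)$.
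\end{lemma}

\begin{proof}
By symmetry we may assume $t_\g\le t_{\g'}$. Let $k$ be the integer with $k<t_\g\le k+1$, so that $k<T-H$. There are $O(e^{hk})$ choices for $\g$. Given $\g$, the direction of $\g'$ lies in an arc of $\mu_x$-mass $O(se^{-hT})$. By Lemma \ref{layer}, the number of choices for $\g'$ is
\[
\ll\sum_{k\le k'\le T}\big(1+se^{h(k'-T)}\big)\ll T-k+s .
\]
Summing over $k<T-H$ gives the bound.
\end{proof}

\subsection{Equidistribution in short arcs}

\begin{lemma}\label{short}
Fix $H>0$. Let $T_n\to\infty$, and let $J_n$ be arcs with $\bar\mu_x(J_n)\to0$ and $N(T_n)\bar\mu_x(J_n)\to\infty$. Then
\[
n^H_{T_n}(J_n)\sim(1-e^{-hH})\,N(T_n)\,\bar\mu_x(J_n).
\]
\end{lemma}

\begin{proof}
It suffices to show that every subsequence has a further subsequence along which this holds. Choose $c_0>0$ smaller than all the masses $\mu_{v,t}(I^\pm(v))$, and define $t_n$ by $e^{ht_n}\mu_x(J_n)=c_0$. Then $t_n\to\infty$ and $L_n:=T_n-t_n\to\infty$. Let $v_n$ be the tangent vector at time $t_n$ of the ray from $x$ to an endpoint of $J_n$. Since $\mu_{v_n,t_n}(J_n)=c_0$, we have $J_n\subset I(v_n)$.

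Translate $x$, $v_n$ and $J_n$ by an element of $\G$ so that $v_n$ lies in a fixed compact set, and call the translated observer $x_n$. The orbit $\G y$ is unchanged. Along a subsequence we have $v_n\to v$ and $x_n\to v^-$, and $J_n$ converges to an arc $J\subset I(v)$ with $\mu_{v,\infty}(J)=c_0$. Put $p=\pi v$.

Consider an orbit point $z$ that is counted. By Lemma \ref{thin}, the ray from $x_n$ through $z$ passes at bounded distance from $p$, and $z$ lies at distance $L_n+O_H(1)$ beyond that place. So in $\overline X$ the point $z$ is at distance $o(1)$ from the endpoint of the ray, and hence from $J$, uniformly. Conversely, suppose that $z_n\in X$ tends to a point $\xi\in J$. Then the direction of $z_n$ seen from $x_n$ tends to $\xi$, and
\[
d(x_n,z_n)=t_n+d(p,z_n)-2(v^-|\xi)_p+o(1).
\]

By Theorem \ref{roblin}, the measures
\[
e^{-hL_n}\sum_{z\in\G y}\delta_{(z,\,d(p,z)-L_n)}
\]
converge vaguely on $\overline X\times\R$ to $\norm{\mu_y}\,\mu_p\otimes he^{hu}du$. By the preceding paragraph, our counting conditions converge, away from the boundary, to those defining the region
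\[
\{(\xi,u)\in\partial X\times\R:\ \xi\in J,\ -H\le u-2(v^-|\xi)_p\le0\}.
\]
The boundary of this region in $\partial X\times\R$ has measure zero. The count is therefore asymptotic to
\[
e^{hL_n}\norm{\mu_y}(1-e^{-hH})\int_Je^{2h(v^-|\xi)_p}\,d\mu_p(\xi).
\]
The last integral is $\mu_{v,\infty}(J)=c_0$. For the original arcs, $c_0e^{hL_n}=e^{hT_n}\mu_x(J_n)$, and the asymptotic formula for $N$ completes the proof.
\end{proof}

\begin{corollary}\label{count-mass}
Let $\delta(T)\to0$. Uniformly over all arcs $J$ with $\bar\mu_x(J)\le\delta(T)$,
\[
n_T(J)=(1+o(1))\,N\bar\mu_x(J)+O(T).
\]
\end{corollary}

\begin{proof}
If $N\bar\mu_x(J)\le T$, then $n_T(J)\ll T$ by Lemma \ref{layer}. Otherwise Lemma \ref{short} applies, and it does so uniformly because the sequences in it are arbitrary. By Lemma \ref{layer},
\[
n_T(J)-n_T^H(J)\ll T+e^{-hH}N\bar\mu_x(J),
\]
and $H$ may be taken arbitrarily large.
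\end{proof}

\section{Proofs of the main theorems}\label{proofs}

We begin with Theorem \ref{thm-unfolded}, which is used in the other two proofs.

\subsection{Proof of Theorem \ref{thm-unfolded}}
For $\eta\in\partial X$, let $v$ be the unit vector at $y$ with $v^-=\eta$. For $M\in\G$, let $\zeta_M(\eta)$ be the forward endpoint of the geodesic from $\eta$ through $My$. Let $A_M(\eta)$ be the arc between $\zeta_1(\eta)=v^+$ and $\zeta_M(\eta)$ that avoids $\eta$. Put
\[
b_M(\eta):=\lim_{p\to\eta}\big(d(p,My)-d(p,y)\big)
\]
and
\begin{equation}\label{defwl}
\begin{aligned}
w_M(\eta)&:=\min\big(1,e^{-hb_M(\eta)}\big),\\
\ell_M(\eta)&:=\pm\norm{\mu_y}\int_{A_M(\eta)}e^{2h(\eta|\xi)_y}\,d\mu_y(\xi).
\end{aligned}
\end{equation}
The sign is positive if $A_M(\eta)$ leaves $v^+$ in the positive direction. The integral equals $\mu_{v,\infty}(A_M(\eta))$. For $M\ne1$, the function $\ell_M$ vanishes only at the two ends of the geodesic through $y$ and $My$, so it is non-zero $\bar\mu_y$-almost everywhere.

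The same definitions make sense for an observer $p=\pi g_{-t}v$ at a large finite distance $t$ from $y$, with $\mu_{v,t}$ in place of $\mu_{v,\infty}$. By Section \ref{rescaling}, this extends $b_M$ and $\ell_M$ continuously to a neighbourhood of $\partial X$ in $\overline X$.

\smallskip
\emph{A fixed relative position.} Choose $\g\in\G_T$ uniformly at random, and put $p=\g^{-1}x$ and $\rho=T-t_\g$. By Theorem \ref{roblin}, the pair $(p,\rho)$ converges in distribution to a pair $(\eta,\rho)$ with law
\[
\mathbb P:=\bar\mu_y\otimes he^{-h\rho}\,d\rho\qquad\text{on }\partial X\times[0,\infty).
\]
Fix $M$ and translate the picture by $\g^{-1}$. The element $\g M$ has depth $\rho-b_M(p)$. The signed unfolded length of the short arc from $\xi_\g$ to $\xi_{\g M}$ is
\[
\frac{Ne^{-ht_\g}}{\norm{\mu_x}\norm{\mu_y}}\,\ell_M(p)=(1+o(1))\,e^{h\rho}\ell_M(p).
\]

\smallskip
\emph{Only finitely many positions matter.} Fix $s$ and $H$. Suppose that $\g,\g M\in\G_T$ have depth at most $H$ and form a pair counted by $\Rt_T(s)$. The arc joining their directions has $\mu_{v_\g,t_\g}$-mass $O(s)$. For large $T$, Lemmas \ref{shadow} and \ref{thin} show that the ray from $x$ through $\g My$ passes within distance $O_s(1)$ of $\g y$. Since $\abs{t_{\g M}-t_\g}\le H$, we get $d(y,My)=O_{s,H}(1)$. So $M$ lies in a finite set independent of $T$.

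The same argument with $t=\infty$ shows that only finitely many of the events
\[
\mathcal E_M^H:=\{\rho\le H,\ \ 0\le\rho-b_M(\eta)\le H,\ \ e^{h\rho}\abs{\ell_M(\eta)}\le s\}
\]
are non-empty. Their boundaries are $\mathbb P$-null, because $\rho$ is independent of $\eta$ and has no atoms. Let $\Rt^H_T(s)$ be the part of $\Rt_T(s)$ coming from pairs with both depths at most $H$. We conclude that
\[
\Rt_T^H(s)\longrightarrow\Rt^H(s):=\sum_{M\ne1}\mathbb P(\mathcal E^H_M).
\]

\smallskip
\emph{Proof of (i).} By Lemma \ref{tail},
\begin{equation}\label{tailbound}
0\le\Rt_T(s)-\Rt^H_T(s)\ll e^{-hH}(H+s).
\end{equation}
Letting $H\to\infty$ and using monotone convergence, we see that $\Rt_T(s)$ converges to the finite sum
\[
\sum_{M\ne1}\mathbb P\big(b_M(\eta)\le\rho,\ e^{h\rho}\abs{\ell_M(\eta)}\le s\big).
\]
The variable $e^{-h\rho}$ is uniform on $(0,1]$, and the conditions confine it to the interval $[\abs{\ell_M}/s,\,w_M]$. This gives \eqref{Rformula}.

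\smallskip
\emph{Proof of (ii).} Since $\ell_M\ne0$ almost everywhere, dominated convergence gives $\Rt(s)\to0$ as $s\to0$. The function
\[
s\Rt(s)=\sum_{M\ne1}\int(sw_M-\abs{\ell_M})_+\,d\bar\mu_y
\]
is finite and convex. It is therefore locally Lipschitz, and its right derivative may be computed term by term. This gives the formula for $\Rt'$.

Now let $s_n\to\infty$, and choose $T_n\to\infty$ so fast that $s_n/N(T_n)\to0$ and $\abs{\Rt^H_{T_n}(s_n)-\Rt^H(s_n)}\le1$. Apply Lemma \ref{short} to the arc of unfolded length $2s_n$ centred at the direction of each element of depth at most $H$. We get $\Rt^H(s_n)\sim2s_n(1-e^{-hH})^2$. By \eqref{tailbound}, it follows that $\Rt(s)\sim2s$. Convexity then yields $(s\Rt(s))'\sim4s$, and so $\Rt'(s)\to2$.

\smallskip
\emph{Proof of (iii).} Let $G_T(s)$ be the proportion of $\g\in\G_T$ such that no other element has its direction in the closed positive arc of unfolded length $s$ starting at $\xi_\g$. This differs from the proportion of unfolded gaps greater than $s$ only because of coinciding directions. The difference is at most $\Rt_T(0)$, which tends to $0$ by (i) and (ii).

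By Lemma \ref{tail}, discarding the elements of depth greater than $H$ changes $G_T(s)$ by $O(e^{-hH}(H+s))$. After this truncation, the condition on $\g$ involves only finitely many $M$. As above, it converges to an event with $\mathbb P$-null boundary. Letting $H\to\infty$, we obtain
\begin{equation}\label{gapformula}
G_T(s)\longrightarrow\mathbb P\big(e^{h\rho}\ell_M(\eta)\notin(0,s]\text{ for all $M$ with }b_M(\eta)\le\rho\big).
\end{equation}
No mass escapes to infinity, because the unfolded gaps have mean $1$. No mass accumulates at $0$, because $1-G_T(s)\le\Rt_T(s)$. \qed

\subsection{Proof of Theorem \ref{thm-pair}}
Lemma \ref{exponents} gives $0<D<1$. In view of \eqref{cx}, we must show that
\begin{equation}\label{goal}
R_T(r)=(1+o(1))\,N\mathcal C(r)+o(1).
\end{equation}
Write $\bar\mu=\bar\mu_x$. As $\bar\mu$ has no atoms, Corollary \ref{count-mass} applies to all arcs of angle $O(r)$. We apply it twice, using the identities
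\begin{align}
R_T(r)&=\frac1N\sum_{\g\in\G_T}\big(n_T(B(\xi_\g,r))-1\big),\label{first}\\
\sum_{\g\in\G_T}\bar\mu\big(B(\xi_\g,r)\big)&=\int n_T\big(B(\zeta,r)\big)\,d\bar\mu(\zeta).\label{second}
\end{align}
This gives $R_T(r)=(1+o(1))N\mathcal C(r)+O(T)$, which proves \eqref{goal} when $Nr^D\ge T^2$. It remains to treat the range $Nr^D<T^2$, where the error $O(T)$ must be removed.

\smallskip
\emph{Crowded directions are rare.} Fix $0<\epsilon<1$ and put
\[
E:=\{\xi:N\bar\mu(B(\xi,2r))\ge\epsilon\},\qquad E':=\{\xi:N\bar\mu(B(\xi,4r))\ge\epsilon\}.
\]
Note that $B(\xi,2r)\subset E'$ whenever $\xi\in E$. Markov's inequality and Theorem \ref{integral} with $q=1/2$ give
\[
\bar\mu(E')\ll_\epsilon N^{1/2}r^{D_{1/2}}\le N^{1/2}(T^2/N)^{D_{1/2}/D}.
\]
Since $D_{1/2}/D>1/2$ by Lemma \ref{exponents}, the right-hand side decays exponentially in $T$.

Cover the directions $\xi_\g$ that lie in $E$ by a minimal family of arcs $B(\xi_\g,2r)$ with $\xi_\g\in E$. No point lies in more than two of these arcs. Each such arc $J$ is contained in $E'$ and satisfies
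\[
n_T(J)\ll N\bar\mu(J)+T\ll_\epsilon TN\bar\mu(J).
\]
So $\#\{\g\in\G_T:\xi_\g\in E\}\ll_\epsilon TN\bar\mu(E')$. We conclude that
\begin{equation}\label{rare}
\bar\mu(E)=o(1/T),\qquad \#\{\g\in\G_T:\xi_\g\in E\}=o(N/T).
\end{equation}

\smallskip
\emph{The sum \eqref{first}.} A pair with $\xi_\g\notin E$ and $\angle(\g,\g')\le r$ is counted by $\Rt_T(\epsilon)$. Such pairs therefore contribute at most $\Rt(\epsilon)+o(1)$. To the terms with $\xi_\g\in E$ we apply Corollary \ref{count-mass}. By \eqref{rare}, the errors $O(T)$ contribute $o(1)$ in total. Moreover $\sum_{\xi_\g\notin E}\bar\mu(B(\xi_\g,r))\le\epsilon$. Hence
\[
R_T(r)=(1+o(1))\sum_{\g\in\G_T}\bar\mu\big(B(\xi_\g,r)\big)+O\big(\epsilon+\Rt(\epsilon)\big)+o(1).
\]

\smallskip
\emph{The integral \eqref{second}.} If $B(\xi_\g,r)$ contains a point $\zeta\notin E$, then it lies in $B(\zeta,2r)$ and has $\bar\mu$-mass less than $\epsilon/N$. Thus
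\[
\int_{\partial X\setminus E}n_T\big(B(\zeta,r)\big)\,d\bar\mu(\zeta)=\sum_{\g\in\G_T}\bar\mu\big(B(\xi_\g,r)\setminus E\big)\le\epsilon .
\]
By Corollary \ref{count-mass} and \eqref{rare}, the integral over $E$ equals
\[
(1+o(1))\,N\int_E\bar\mu\big(B(\zeta,r)\big)\,d\bar\mu(\zeta)+o(1)=(1+o(1))\,N\mathcal C(r)+O(\epsilon)+o(1).
\]
Altogether,
\[
R_T(r)=(1+o(1))\,N\mathcal C(r)+O\big(\epsilon+\Rt(\epsilon)\big)+o(1),
\]
with an implied constant independent of $\epsilon$. Since $\Rt(\epsilon)\to0$ as $\epsilon\to0$, this proves \eqref{goal}. \qed

\subsection{Proof of Theorem \ref{thm-gaps}}
Divide $\partial X$ into $\lfloor N/T^2\rfloor$ half-open arcs of equal $\bar\mu_x$-mass. By Corollary \ref{count-mass}, each of them contains $(1+o(1))T^2$ directions, uniformly. Each arc $J$ of the partition has $\mu_x(J)=e^{-ht}$ with $t=T+O(\log T)$. So Lemma \ref{convert} gives
\[
S_T(\xi)=-\log\theta_x(J)+O(\log T)\qquad\text{for all }\xi\in J .
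\]
Thus $S_T$ varies by $o(\sqrt T)$ on each arc, and the counting measure and $\bar\mu_x$ give each arc asymptotically the same weight. By Lemma \ref{circles}(ii), the variable $(S_T(\xi_\g)-\chi T)/\sqrt T$ converges in distribution to $\mathcal N(0,\sigma^2)$ when $\g$ is uniform in $\G_T$.

Order $\G_T$ cyclically by direction, breaking ties arbitrarily, and let $J_\g$ be the arc from $\xi_\g$ to the next direction. Let $\epsilon>0$. By Theorem \ref{thm-unfolded}(iii) there is an $L$ such that, for large $T$,
\[
1/L\le N\bar\mu_x(J_\g)\le L
\]
for all but $\epsilon N$ elements $\g$. For these elements, Lemma \ref{convert} gives
\[
\log\theta_x(J_\g)=-S_T(\xi_\g)+O_L(1).
\]
The numbers $\theta_x(J_\g)$ are the gaps. As $\epsilon$ is arbitrary and the normal law is symmetric, the theorem follows. \qed

\section{Geometric information contained in the angles}\label{rigidity}

In constant curvature we have $\bar\mu_x=\theta_x/2\pi$. Unfolding is then multiplication of angles by $N/2\pi$, and Theorem \ref{thm-unfolded} gives the convergence proved in \cite{KK,MV} for closed surfaces.

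In all other cases, Theorem \ref{thm-pair} shows that $R_T(s/N)\to\infty$ for every $s>0$. Theorem \ref{thm-gaps} shows that, for fixed $L$, the proportion of gaps in an interval $[a,La]$ tends to $0$ uniformly in $a>0$, since the limiting distribution function is continuous. Combining the two cases, we see that the angles observed from one point decide whether the metric has constant curvature.

\begin{theorem}
For a closed oriented negatively curved surface $\Sigma$ and any $x,y\in X$, the following are equivalent.
\begin{enumerate}[(i)]
\item The curvature of $\Sigma$ is constant.
\item For some $s>0$ we have $\liminf_{T\to\infty}R_T(s/N)<\infty$.
\item There are numbers $a_T>0$ such that the distribution of the gaps divided by $a_T$ converges to a probability measure on $(0,\infty)$.
\end{enumerate}
\end{theorem}

\begin{thebibliography}{99}

\bibitem{BPPZ} F.~P. Boca, V.~Pa\c{s}ol, A.~A. Popa and A.~Zaharescu, \emph{Pair correlation of angles between reciprocal geodesics on the modular surface}, Algebra Number Theory \textbf{8} (2014).

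\bibitem{BPZ} F.~P. Boca, A.~A. Popa and A.~Zaharescu, \emph{Pair correlation of hyperbolic lattice angles}, Int. J. Number Theory \textbf{10} (2014).

\bibitem{BR} R.~Bowen and D.~Ruelle, \emph{The ergodic theory of Axiom A flows}, Invent. Math. \textbf{29} (1975).

\bibitem{Ea} G.~K. Eagleson, \emph{Some simple conditions for limit theorems to be mixing}, Teor. Verojatnost. i Primenen. \textbf{21} (1976).

\bibitem{HP} M.~W. Hirsch and C.~C. Pugh, \emph{Smoothness of horocycle foliations}, J. Differential Geom. \textbf{10} (1975).

\bibitem{Ka} A.~Katok, \emph{Entropy and closed geodesics}, Ergodic Theory Dynam. Systems \textbf{2} (1982).

\bibitem{KK} D.~Kelmer and A.~Kontorovich, \emph{On the pair correlation density for hyperbolic angles}, Duke Math. J. \textbf{164} (2015).

\bibitem{LW} K.-S. Lau and J.~Wang, \emph{Mean quadratic variations and Fourier asymptotics of self-similar measures}, Monatsh. Math. \textbf{115} (1993).

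\bibitem{Lu} C.~Lutsko, \emph{Directions in orbits of geometrically finite hyperbolic subgroups}, Math. Proc. Cambridge Philos. Soc. \textbf{171} (2021).

\bibitem{Ma} G.~A. Margulis, \emph{On some aspects of the theory of Anosov systems}, Springer, 2004.

\bibitem{MV} J.~Marklof and I.~Vinogradov, \emph{Directions in hyperbolic lattices}, J. Reine Angew. Math. \textbf{740} (2018).

\bibitem{PP} W.~Parry and M.~Pollicott, \emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics}, Ast\'erisque \textbf{187--188} (1990).

\bibitem{PPS} F.~Paulin, M.~Pollicott and B.~Schapira, \emph{Equilibrium states in negative curvature}, Ast\'erisque \textbf{373} (2015).

\bibitem{PW} Y.~Pesin and H.~Weiss, \emph{A multifractal analysis of equilibrium measures for conformal expanding maps and Moran-like geometric constructions}, J. Stat. Phys. \textbf{86} (1997).

\bibitem{PS} M.~Pollicott and R.~Sharp, \emph{Correlations for pairs of closed geodesics}, Invent. Math. \textbf{163} (2006).

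\bibitem{PUZ} F.~Przytycki, M.~Urba\'nski and A.~Zdunik, \emph{Harmonic, Gibbs and Hausdorff measures on repellers for holomorphic maps, I}, Ann. of Math. \textbf{130} (1989).

\bibitem{Ra1} M.~Ratner, \emph{The central limit theorem for geodesic flows on $n$-dimensional manifolds of negative curvature}, Israel J. Math. \textbf{16} (1973).

\bibitem{Ra2} M.~Ratner, \emph{Anosov flows with Gibbs measures are also Bernoullian}, Israel J. Math. \textbf{17} (1974).

\bibitem{RS} M.~S. Risager and A.~S\"odergren, \emph{Angles in hyperbolic lattices: the pair correlation density}, Trans. Amer. Math. Soc. \textbf{369} (2017).

\bibitem{Ro} T.~Roblin, \emph{Ergodicit\'e et \'equidistribution en courbure n\'egative}, M\'em. Soc. Math. Fr. \textbf{95} (2003).

\bibitem{Zh} X.~Zhang, \emph{The gap distribution of directions in some Schottky groups}, J. Mod. Dyn. \textbf{11} (2017).

\end{thebibliography}

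\end{document}
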